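\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ob}{\breve{\mathcal O}}
\newcommand{\GG}{\mathcal G}
\newcommand{\NN}{\mathcal N}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\mm}{\mathfrak m}
\newcommand{\MM}{\mathfrak M}
\newcommand{\Sat}{\mathcal S}
\newcommand{\HH}{\mathsf H}
\newcommand{\Nm}{\mathrm N}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Res}{Res}
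\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator*{\avg}{avg}

\title{An arithmetic fundamental lemma for cyclic extensions of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K/F$ be a cyclic extension of $p$-adic fields of any degree, and let $x$ be a regular Galois-semilinear endomorphism of a formal $\OO_K$-module of any height. We compute the length of the locus in the Lubin--Tate space to which $x$ lifts. When $K/F$ is unramified, this length is the derivative of an orbital integral on the cyclic quiver. This gives an arithmetic fundamental lemma in every degree, whose quadratic case is the linear AFL for the unit function. For general $K/F$, wild ramification included, the length is an orbital integral involving the operator that produces the local terms of Weil's explicit formula. Both results come from a fixed point formula for twisted Frobenius--Hecke correspondences, valid at every level of the Lubin--Tate tower.
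\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
A basic local ingredient of the Gross--Zagier formula \cite{GZ} is Gross's computation \cite{Gr} of how far an endomorphism of a supersingular formal group extends along a canonical lifting. This computation has been generalized in two directions.

One direction raises the dimension. Qirui Li \cite{L1} considers two CM cycles, attached to quadratic extensions, in the Lubin--Tate space of height $2h$. He expresses their intersection number as an integral of an inverse resultant. W.~Zhang's linear arithmetic fundamental lemma (AFL), stated as \cite[Conjecture 1]{L1}, predicts that this number is the derivative of an orbital integral. In the literature known to us, it is proved for $h=1$ \cite{L1} and for the unit function when $h=2$ \cite{L2}. The same is true of its biquadratic variant \cite{HL,L3}. Reductions of related conjectures to it are given in \cite{LM,HM}.

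The other direction raises the degree of the CM field. This was done by Howard \cite{Ho} and by Andreatta, Goren, Howard and Madapusi Pera \cite{AGHM}, in situations where the CM cycle is a single arithmetic point.

In this article we let both the dimension and the degree be arbitrary. At first sight the quadratic hypothesis is forced, since the CM cycle of an extension of degree $k$ has dimension $h$ in a space of dimension $kh$. However, an intersection of unramified quadratic CM cycles is also the locus, inside one of them, where a semilinear endomorphism lifts. Such a locus turns out to be cut out by $h$ equations for every $k$. We compute its length and show that it satisfies an AFL.

\subsection{Main results --- the unramified case}
Let $F$ be a finite extension of $\mathbb Q_p$, with uniformizer $\varpi$, residue field $\FF_q$ and normalized absolute value $|\cdot|$. Let $K/F$ be cyclic of degree $k$, and let $\tau$ generate its Galois group. We assume $k\geq2$ unless the contrary is stated. Write $\OO=\OO_K$, let $\pi$ be a uniformizer of $K$, and let $Q=q^f$ be the residue cardinality of $K$. Let $\Ob$ be the ring of integers of the completed maximal unramified extension of $K$, and let $\FF$ be its residue field.

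Fix a one-dimensional formal $\OO$-module $\GG$ of height $h$ over $\FF$. Its deformation space is $\NN_0=\Spf\Ob[[u_1,\dots,u_{h-1}]]$. The ring $\OO_D=\End_{\OO_F}(\GG)$ is the maximal order of a central division algebra $D$ of degree $kh$ over $F$. Let $D_K$ be the centralizer of $K$ in $D$.

\begin{defi}
A nonzero $x\in\OO_D$ is \emph{semilinear} if $xa=\tau(a)x$ for all $a\in K$. Its \emph{invariant polynomial} $P_x$ is the reduced characteristic polynomial of $x^k\in D_K$. We call $x$ \emph{regular} if $P_x$ is separable. We write $Z(x)\subset\NN_0$ for the closed formal subscheme to which $x$ lifts, and put
\[
\Int(x)=\len\OO_{Z(x)},\qquad \deg x=q^v .
\]
\end{defi}

Conjugation by $x$ shows that $P_x\in F[T]$. If $x$ is regular, then $P_x$ is irreducible because $D_K$ is a division algebra. We then fix $w\in\GL_h(F)$ with characteristic polynomial $P_x$. Taking reduced norms gives $\ord_F\det w=v$.

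Haar measures on general linear groups give volume one to the standard maximal compact subgroup. We put
\[
\Orb(w,\Psi)=\frac1h\int_{\GL_h(F)/\varpi^{\ZZ}}\Psi(awa^{-1})\,da .
\]
Let $\zeta$ be a primitive $k$-th root of unity, and let $\eta$ be the unramified character of $F^\times$ with $\eta(\varpi)=\zeta$. Let $\one$ be the characteristic function of $\Mat_h(\OO_F)$. Form the convolution on $\GL_h(F)$
\[
\Psi_s=\bigl(|\det|^s\,\one\bigr)*\bigl(\eta(\det)\,\one\bigr)*\cdots*\bigl(\eta^{k-1}(\det)\,\one\bigr).
\]
Then $\Orb(w,\Psi_s)$ is an orbital integral for $\GL_h(F)^k$ acting on representations of the cyclic quiver with $k$ vertices. Explicitly,
\begin{equation}\label{chains}
\Orb(w,\Psi_s)=\frac1h\sum_{\Lambda_0\supset\Lambda_1\supset\cdots\supset\Lambda_k=w\Lambda_0}
q^{-sd_0}\,\zeta^{\,d_1+2d_2+\cdots+(k-1)d_{k-1}} .
\end{equation}
The sum is finite. It runs over chains of lattices in $F^h$ modulo $\varpi^\ZZ$, and $d_j$ is the length of $\Lambda_j/\Lambda_{j+1}$.

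\begin{thm}[The AFL in degree $k$]\label{A}
Let $K/F$ be unramified and let $x$ be regular. Then $\Int(x)$ is finite, $\Orb(w,\Psi_0)=0$, and
\[
\Int(x)=-\frac1{\log q}\,\frac{d}{ds}\Big|_{s=0}\Orb(w,\Psi_s).
\]
\end{thm}

There is no restriction on $h$, on $k$ or on $p$. The generator $\tau$ need not be the Frobenius.

\subsection{Main results --- ramification and level structures}
Now let $K/F$ be any cyclic extension. For $g\in\GL_h(K)$ put $\Nm g=\tau^{k-1}(g)\cdots\tau(g)g$. Its characteristic polynomial $P_{\Nm g}$ lies in $F[T]$. Define
\[
\kappa_x(g)=\frac{|\det\Nm g|^h}{|\Res(P_x,P_{\Nm g})|}.
\]

We say that $\Phi\in C_c^\infty(\GL_h(F))$ is a \emph{transfer} of $\phi\in C_c^\infty(\GL_h(K))$ if
\begin{equation}\label{transfer}
\int_{\GL_h(K)}\phi(g)\,u(P_{\Nm g})\,dg=\int_{\GL_h(F)}\Phi(g)\,u(P_g)\,dg
\end{equation}
for every continuous function $u$ on monic polynomials of degree $h$. Transfers exist by \cite{AC}; see \S\ref{bc}.

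Fix an additive character $\psi$ of $F$ with conductor $\OO_F$. Let $d^+g$ be the additive measure on $\Mat_h(F)$ giving $\Mat_h(\OO_F)$ volume one, and put $\widehat\Phi(\xi)=\int\Phi(g)\psi(\operatorname{tr}g\xi)\,d^+g$. Define
\begin{equation}\label{cond}
\HH\Phi=\ord_F(\det)\,\Phi+\Phi^\natural,\qquad
\Phi^\natural(g)=\int\ord_F(\det\xi)\,\widehat\Phi(\xi)\,\psi(-\operatorname{tr}g\xi)\,d^+\xi .
\end{equation}
For $h=1$ this is, up to the factor $-\log q$, Burnol's conductor operator \cite{Bu}. Following Haran \cite{Ha}, Burnol uses it to express the local terms of Weil's explicit formula. For general $h$, its spectral multiplier is the logarithmic derivative of the Godement--Jacquet $\gamma$-factor, divided by $\log q$. We need this only for spherical functions, where it is Lemma~\ref{satake}.

\begin{thm}\label{B}
Let $x$ be regular. Let $\phi$ be the characteristic function of the set of $g\in\Mat_h(\OO)$ with $f\ord_K\det g\leq v$. Let $\Phi$ be a transfer of $\phi$ that vanishes on the conjugacy class of $w$. Then $\Int(x)$ is finite, and
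\[
\Int(x)=\int_{\GL_h(K)}\phi(g)\,\kappa_x(g)\,dg=\Orb(w,\HH\Phi).
\]
\end{thm}

Theorem~\ref{B} comes from a formula on the whole tower. Put $\Gamma_0=\GL_h(\OO)$, and $\Gamma_m=1+\pi^m\Mat_h(\OO)$ for $m\geq1$. Let $x$ be semilinear and let $g\in\Mat_h(\OO)\cap\GL_h(K)$. Put
\[
n=\ord_K\det g,\qquad r=v-fn,
\]
and call $(x,g)$ \emph{admissible} if $r\geq0$. An admissible pair defines a correspondence on the Lubin--Tate space with Drinfeld level $\pi^m$. One twists the $\OO$-action by $\tau$, divides by a subgroup determined by $g$, and applies the $q^r$-Frobenius. For $r>0$ the correspondence lives on the special fiber, which is in general singular and non-reduced. Let $i_m(x,g)$ be the normalized length of its fixed point scheme (Definition~\ref{fix}).

\begin{thm}\label{C}
Allow $k=1$. Let $(x,g)$ be admissible and let $m\geq0$. Assume that $\kappa_x$ is finite on $g\Gamma_m$; this is automatic if $k\geq2$ and $x$ is regular. Then
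\[
i_m(x,g)=\frac1{\vol(\Gamma_m)}\int_{g\Gamma_m}\kappa_x(g')\,dg' .
\]
If $x$ is regular, this number equals $\Orb(w,\HH\Phi)$ for every transfer $\Phi$ of $\vol(\Gamma_m)^{-1}\one_{g\Gamma_m}$ that vanishes on the conjugacy class of $w$.
\end{thm}

\subsection{The linear AFL}
Let $K/F$ be unramified. Then $Z(x)$ is the intersection of the CM cycle $\NN_0$ with its translate by $1+x$ in the Lubin--Tate space of height $kh$ (Lemma~\ref{twocycles}). When $k=2$, every regular translate has this form. So Theorem~\ref{A} has the following consequence.

\begin{cor}\label{D}
The linear AFL \cite[Conjecture 1]{L1} holds for the unit function, for all $h$ and all $p$-adic fields $F$, with the measure on the stabilizer normalized as in \S\ref{quad}.
\end{cor}

All our results are local. We do not claim a global height formula for $k>2$, and we do not treat the other Hecke functions in \cite[Conjecture 1]{L1}.

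\subsection{Outline of contents}
We construct the correspondences in \S\ref{s2} and count their fixed points in \S\ref{s3}. The plan of \S\ref{s3} is taken from \cite{L1}, where it is traced to the infinite level description of Weinstein \cite{We}. One raises the level until the space looks like $\GG^h$, computes a degree there, and averages. For $k=2$ and $h=1$, an integral formula for lifting endomorphisms is derived in this way in \cite{L4}. In our setting there is no ambient space in which to apply a projection formula. We average instead by a higher-dimensional form of Tate's argument for Herbrand's theorem \cite[IV, \S1]{Se}. Fixed points on the generic fiber, a different problem, were counted by Strauch \cite{St}.

Two further steps are needed. In \S\ref{s4} we prove an Eichler--Shimura type relation, which writes the cycle of all semilinear isogenies as a sum of our correspondences. In \S\ref{s5} we show that the inverse resultant is the kernel of $\HH$ on orbital integrals. The cutoff used there is in the spirit of Connes's local trace formula \cite{Co}.

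In \S\ref{s6} we combine these steps with cyclic base change. The use of base change goes back to Guo's proof of the Guo--Jacquet fundamental lemma \cite{Gu}. Section~\ref{s7} treats the cases $k=2$ and $h=2$.

\section{Twisted correspondences on the Lubin--Tate tower}\label{s2}

In this section and the next, $k=1$ is allowed. Put $W=W(\FF)\subset\Ob$.

\subsection{The tower}
A deformation of $\GG$ is a formal $\OO$-module law reducing to $\GG$, taken up to isomorphisms that reduce to the identity. A homomorphism of special fibers has at most one lift, and lifting is a closed condition \cite[Proposition 2.9]{RZ}. Let $X$ be the universal deformation over $A_0=\Ob[[u_1,\dots,u_{h-1}]]$. For a ring homomorphism $\alpha$, we write $\alpha_*X$ for the law obtained by applying $\alpha$ to all coefficients.

For $m\geq1$, let $A_m$ classify deformations with a Drinfeld basis of the $\pi^m$-torsion. We write the universal basis as a column $y=(y_1,\dots,y_h)^t$. Matrices over $\OO$ act on such columns through the formal module structure. We use the following facts \cite[\S4]{Dr}, \cite[\S2]{St}.
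\begin{itemize}
\item The ring $A_m$ is regular of dimension $h$, and $y$ is a regular system of parameters.
\item For $M\geq m\geq0$, the transition map $A_m\to A_M$ is finite flat. After inverting $p$ it is Galois with group $\Gamma_m/\Gamma_M$, the automorphisms being $y\mapsto\sigma y$. We write $[A_M:A_m]$ for its degree.
\end{itemize}

\subsection{The resultant as a degree}
An element $e\in\Mat_h(\OO_D)$ defines an endomorphism of $\GG^h$, and
\begin{equation}\label{degree}
\len\OO_{\ker e}=|\Nrd e|^{-1}.
\end{equation}
This reduces to diagonal matrices by the Cartan decomposition, as in \cite[\S5]{L1}.

\begin{lem}\label{res}
For $g\in\GL_h(K)$ we have $\kappa_x(g)=|\Nrd(1-g^{-1}x)|^{-1}$. If $k\geq2$ and $x$ is regular, this number is finite.
\end{lem}

\begin{proof}
Over $\overline F$, the standard representation of $\Mat_h(D)$ is the sum of $k$ eigenspaces for $K$. They are permuted cyclically by $g^{-1}x$. So $\Nrd(1-g^{-1}x)$ is the determinant of $1-(g^{-1}x)^k$ on one of them. We have
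\[
(g^{-1}x)^k=(\Nm g)^{-1}\otimes x^k\in\Mat_h(K)\otimes_KD_K .
\]
The determinant is therefore $\pm\Res(P_x,P_{\Nm g})/(\det\Nm g)^h$.

Suppose that $x$ is regular and the resultant vanishes. Then $P_{\Nm g}=P_x$. Let $C$ be the algebra generated over $K$ by a symbol $\theta$, subject to $\theta a=\tau(a)\theta$ and $P_x(\theta^k)=0$. It is a cyclic algebra of degree $k$ over the field $F[T]/(P_x)$. It maps to $D$ by $\theta\mapsto x$, so it is a division algebra, of dimension $k^2h$ over $F$. It also acts on row vectors $b\in K^h$ by $\theta(b)=\tau(b)g$. Hence $kh\geq k^2h$, which forces $k=1$.
\end{proof}

\subsection{The correspondences}
Fix an admissible pair $(x,g)$, with $n$ and $r$ as in the introduction.

\begin{prop}\label{rho}
There are local homomorphisms $\rho\colon A_m\to A_{m+n}$, compatible as $m\geq0$ varies, and an isogeny $\lambda\colon X\to\rho_*X$ with coefficients in $A_n$, with the following properties.
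\begin{enumerate}
\item The map $\rho$ is $\tau^{-1}$ on $\OO$, and is the inverse of the $q^r$-Frobenius on $W$.
\item We have $\lambda\circ[a]=[\tau a]\circ\lambda$ for $a\in\OO$, and the reduction of $\lambda$ satisfies $\bar\lambda(T)^{q^r}=x(T)$.
\item If $m\geq1$ and $y,y'$ are the universal bases of $A_m,A_{m+n}$, then $\rho(y)=\pi^ng^{-1}\lambda(y')$ in $\rho_*X$.
\item The kernel of $\lambda$ is the divisor $\sum_{a\in E}[ay'']$, where $y''$ is the universal basis of $A_n$ and $E=\pi^n\OO^h\tau^{-1}(g)^{-1}/\pi^n\OO^h$. Here $\OO^h$ consists of row vectors, and the kernel is trivial if $n=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $x=\delta x_0$, where $\delta\in\End_\OO(\GG)$ has degree $Q^n$. Then $x_0$ is semilinear of degree $q^r$.

We first recall the Hecke map of \cite[\S4]{Dr} and \cite[\S2]{L1}. Divide $X$ over $A_n$ by the subgroup $\sum[ay'']$, where $a\in\pi^n\OO^hg^{-1}/\pi^n\OO^h$. View the quotient as a deformation of $\GG$ in such a way that the quotient isogeny $\epsilon$ reduces to $\delta$. Over $A_{m+n}$, the column $\pi^ng^{-1}\epsilon(y')$ is a Drinfeld basis of level $\pi^m$. This gives $\Ob$-algebra maps $\beta\colon A_m\to A_{m+n}$ with
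\[
\epsilon\colon X\to\beta_*X,\qquad \beta(y)=\pi^ng^{-1}\epsilon(y').
\]

We next construct the twist. Write $x_0(T)=\xi(T)^{q^r}$, where $\xi\in\FF[[T]]$ has nonzero linear term. Comparing leading terms in $x_0\circ[a]=[\tau a]\circ x_0$ shows that $\tau$ is the $q^r$-power map on $\OO/\pi$. So $\tau$ extends to an automorphism $\tilde\tau$ of $\Ob$ that is the $q^r$-Frobenius on $W$.

Transport $X$ along a lift $\tilde\xi\in T\Ob[[T]]$ of $\xi$, and let $a\in\OO$ act by $\tilde\xi\circ[\tau^{-1}a]\circ\tilde\xi^{-1}$. The reduction of the resulting law is obtained from $\GG$ by taking $q^r$-th roots of all coefficients. It is therefore a deformation of $\GG$ over $A_m$, provided $A_m$ is regarded as an $\Ob$-algebra through $\tilde\tau^{-1}$. It carries the basis $\tilde\xi(y)$. The universal property gives compatible maps $\Theta\colon A_m\to A_m$ extending $\tilde\tau^{-1}$. It also gives a $\tau$-semilinear isomorphism $\vartheta\colon X\to\Theta_*X$ over $A_0$, which reduces to $\xi$ and satisfies $\Theta(y)=\vartheta(y)$.

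Put $\rho=\Theta\circ\beta$ and $\lambda=(\Theta_*\epsilon)\circ\vartheta$. Then (1) and (3) are immediate, and $\bar\lambda(T)^{q^r}=\delta(\xi(T)^{q^r})$ gives (2). Property (4) follows from $a\,\Theta(y'')=\vartheta(\tau^{-1}(a)y'')$.
\end{proof}

\begin{defi}\label{fix}
Let $J_m\subset A_{m+n}$ be the ideal generated by the elements $\rho(b)^{q^r}-b$, for $b$ in the maximal ideal of $A_m$. Put
\[
\Fix_m(x,g)=\Spf A_{m+n}/J_m,\qquad i_m(x,g)=\frac{\len(A_{m+n}/J_m)}{[A_{m+n}:A_m]} .
\]
\end{defi}

If $r=0$, then $\Fix_m(x,g)$ is the equalizer of $\rho$ and the transition map. If $r>0$, taking $b=\pi$ shows that $\pi\in J_m$. In that case $\Fix_m(x,g)$ is the equalizer, on the special fiber, of the transition map and the $\FF$-algebra map $b\mapsto\rho(b)^{q^r}$. Theorem~\ref{C} shows in particular that $i_m(x,g)$ does not depend on the choice of $\delta$.

\section{Computation of fixed point numbers}\label{s3}

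We prove the first formula of Theorem~\ref{C} in three steps. Fix $M\geq\max(m,1)$, and let $y$ be the universal basis of $A_M$. Put
\[
R=A_{M+n},\qquad z=(\rho(y_1)^{q^r},\dots,\rho(y_h)^{q^r})^t\in R^h,
\]
and let $\mm$ be the maximal ideal of $R$.

Let $t=(t_1,\dots,t_h)$ be a regular system of parameters of $A_m$. Every element of the maximal ideal of $A_m$ is a power series in $t$ over $W$ without constant term, and likewise for $A_M$ and $y$. Write $t=U(y)$ for an $h$-tuple $U$ of such series.

\subsection{Step 1: Equations}

\begin{lem}\label{eqs}
The ideal $J_mR$ is generated by the $h$ components of $U(z)-t$. The ideal $J_m$ is generated by the $h$ elements $\rho(t_i)^{q^r}-t_i$.
\end{lem}

\begin{proof}
Let $J'=(U(z)-t)$. Take $b=V(t)$, where $V$ is a series over $W$ without constant term. Then $V(U(z))-b\in J'$. By Proposition~\ref{rho}(1),
\[
V(U(z))\equiv\rho(b)^{q^r}\pmod{p\,\mm},
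\]
with equality if $r=0$. This settles the case $r=0$.

Let $r>0$. Taking $b=\pi$ shows that $J'$ contains $\pi$ times a unit. So both $J'$ and $J_mR$ contain $\pi$, and the congruence shows that they agree modulo $\pi$.

For the second assertion, repeat the argument with $M=m$ and with $t$ in place of $y$.
\end{proof}

\subsection{Step 2: Raising the level}

\begin{lem}\label{herbrand}
If all terms on the right are finite, then
\[
\len(R/J_mR)=\sum_{\sigma\in\Gamma_m/\Gamma_M}\len R/(z-\sigma y).
\]
\end{lem}

\begin{proof}
Write $p=V(t)$. The ring $W[[T_1,\dots,T_h]]/(p-V(T))$ is regular of dimension $h$ and surjects onto $A_m$, so it equals $A_m$. For the same reason $A_M=W[[Y_1,\dots,Y_h]]/(p-V(U(Y)))$. Hence $A_M=A_m[[Y]]/(U(Y)-t)$. Put
\[
R'=R\otimes_{A_m}A_M=R[[Y]]/(U(Y)-t).
\]
By Lemma~\ref{eqs}, $R'/(Y-z)=R/J_mR$.

The local ring $R'$ is finite free over $R$, so it is Cohen--Macaulay and $p$-torsion free. Moreover $R'[1/p]=\prod_\sigma R[1/p]$. Thus $R'$ is reduced, and its irreducible components are the copies of $\Spec R$ given by $Y=\sigma y$. By hypothesis, $Y-z$ is a system of parameters on each component, and hence on $R'$.

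In a Cohen--Macaulay ring, the colength of a system of parameters equals its multiplicity. Multiplicity is additive over the components, which gives the formula.
\end{proof}

\subsection{Step 3: Linearization at high level}

\begin{lem}\label{stable}
Assume that $\kappa_x$ is finite on $g\Gamma_m$. If $M$ is large, then for all $\sigma\in\Gamma_m$,
\[
\len R/(z-\sigma y)=Q^{nh^2}\kappa_x(g\sigma).
\]
\end{lem}

\begin{proof}
Let $y'$ be the universal basis of $R$, so that $y=\pi^ny'$. The maximal ideal of $A_{n+1}$ is generated by the entries of $\pi^{M-1}y'$. These lie in $\mm^M$, because $[\pi](b)\in b\,\mm$ for $b\in\mm$. In particular $p\in\mm^M$, and regularity gives
\[
R/\mm^M=\FF[[y']]/(y')^M .
\]

The coefficients of $X$, $\rho_*X$ and $\lambda$ lie in $A_n$, so they become constants in this quotient. By Proposition~\ref{rho}(2) and (3), the image of $z$ is $\pi^ng^{-1}x(y')$, computed in $\GG$. So the ideal $(z-\sigma y)$ has the same image as the ideal $\mathfrak b_\sigma\subset\FF[[y']]$ defining the kernel of $\pi^n(g^{-1}x-\sigma)$ on $\GG^h$.

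By \eqref{degree} and Lemma~\ref{res}, the colength of $\mathfrak b_\sigma$ is $Q^{nh^2}\kappa_x(g\sigma)$. This is bounded on the compact group $\Gamma_m$. Take $M$ larger than the bound. Then $(y')^{M-1}\subset\mathfrak b_\sigma$, so $\mm^{M-1}\subset(z-\sigma y)+\mm^M$. By Nakayama's lemma $\mm^{M-1}\subset(z-\sigma y)$. The two colengths therefore agree.
\end{proof}

By flatness, $i_m(x,g)=\len(R/J_mR)/[R:A_m]$. We also have $[R:A_m]=[\Gamma_m:\Gamma_M]\,Q^{nh^2}$. Lemmas~\ref{herbrand} and~\ref{stable} now give
\begin{equation}\label{fixformula}
i_m(x,g)=\frac1{\vol(\Gamma_m)}\int_{\Gamma_m}\kappa_x(g\sigma)\,d\sigma .
\end{equation}

\section{The cycle of semilinear isogenies}\label{s4}

In this section $k\geq2$. Let $B=A_0\widehat\otimes_{\Ob}A_0$, a regular local ring of dimension $2h-1$. It carries two universal deformations $X$ and $Y$. We regard it as an $A_0$-algebra through the first factor. Let $I\subset B$ define the locus where $x$ lifts to an isogeny $X\to Y$. Then $Z(x)$ is the intersection of this locus with the diagonal.

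\subsection{A complete intersection}

\begin{lem}\label{ci}
The ring $B/I$ is finite over $A_0$ and is killed by a power of $p$. It is a complete intersection of dimension $h-1$.
\end{lem}

\begin{proof}
Write $\OO=\ZZ_p[a]$, and let $c\in B/I$ be the linear coefficient of the universal lift of $x$. This isogeny divides $[q^v]$, so $c$ divides $q^v$. Semilinearity gives $(\tau a-a)c=0$. Hence a power of $p$ kills $B/I$.

Consider a domain quotient of $B/I$ in which the maximal ideal of $A_0$ vanishes. Over it, $X$ is constant. The kernel of the isogeny is defined by a monic divisor of a power of $T$, hence by $T^{q^v}$. So $Y$ is constant too, and the domain is $\FF$. It follows that $B/I$ is finite over $A_0$, and has dimension at most $h-1$.

It remains to generate $I$ by $h$ elements. Let $\mm_B$ be the maximal ideal of $B$, and put $S=B/(\mm_BI+\mm_B^l)$. For large $l$, the square-zero ideal $IS$ is isomorphic to $I/\mm_BI$, by the Artin--Rees lemma.

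The lift of $x$ over $S/IS$ induces a $\tau$-semilinear map of covariant crystals $\mathbb D(X)_S\to\mathbb D(Y)_S$. By Grothendieck--Messing theory \cite{Me}, the ideal $IS$ is the image of the resulting map
\[
\ker\bigl(\mathbb D(X)_S\to\Lie X_S\bigr)\longrightarrow\Lie Y_S\cong S .
\]
The module $\mathbb D(X)_S$ is free of rank $h$ over $\OO\otimes_{\ZZ_p}S$. In a suitable basis $e_1,\dots,e_h$, the kernel above is generated over this ring by
\[
(a\otimes1-1\otimes a)e_1,\ e_2,\ \dots,\ e_h .
\]
Since $\OO$ acts on $\Lie Y_S$ by scalars, the images of these $h$ elements generate $IS$. We conclude by Nakayama's lemma.
\end{proof}

\subsection{The case of height one}
Let $\Ob'$ be a complete discrete valuation ring containing $\Ob$, with uniformizer $\pi$ and algebraically closed residue field $\Omega$. Let $G$ be the formal $\OO$-module over $\Ob'$ with logarithm $\log_G(T)=\sum_{i\geq0}T^{Q^i}/\pi^i$. Up to isomorphism, it is the only one of height one. Put
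\[
\mu_r=\ord_K\bigl(\tau^{-1}(\pi)^{q^r}-\pi\bigr).
\]
Thus $\mu_r=1$ for $r>0$. The number $\mu_0$ will occur only when $\tau$ acts trivially on $\OO/\pi$, and it is then finite.

For $k=2$, the next lemma is a form of Gross's theorem \cite[Proposition 3.3]{Gr}. We include a proof for all $k$.

\begin{lem}\label{gross}
Let $x'$ be a semilinear endomorphism of $G_\Omega$ of degree $q^s$. The largest $j$ such that $x'$ lifts to $G$ modulo $\pi^j$ is
\[
\ell(s)=\sum_{0\leq i\leq s/f}\mu_{s-fi}.
\]
\end{lem}

\begin{proof}
Let $\mathfrak n$ denote the integral power series without constant term, in one or two variables. For $j\geq1$, the series $\pi^{-j}\log_G(\pi^jT)$ is integral and has linear term $T$. So $\log_G$ permutes $\pi^j\mathfrak n$. Consequently, two elements of $\mathfrak n$ are congruent modulo $\pi^j$ if and only if their logarithms differ by an element of $\pi^j\mathfrak n$.

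For a series $u(T)$, let $\partial u$ be the family consisting of
\[
u(T+_GT')-u(T)-u(T')\qquad\text{and}\qquad u([a]T)-\tau(a)u(T)\quad(a\in\OO).
\]
The logarithms of the power series lifting $x'$ form a coset $u_0+\pi\mathfrak n$. The endomorphism $x'$ lifts modulo $\pi^j$ exactly when this coset contains some $u$ with $\partial u\equiv0\pmod{\pi^j}$. In particular $\partial u_0\equiv0\pmod\pi$.

The coset belonging to $\pi x'$ is $\pi(u_0+\mathfrak n)$. Suppose that $u_1\in\mathfrak n$ and $\partial(u_0+u_1)\equiv0\pmod\pi$. Then $u_1$ reduces to a homomorphism from $G_\Omega$ to the additive group, so $u_1\in\pi\mathfrak n$. Hence, for $j\geq1$, the endomorphism $\pi x'$ lifts modulo $\pi^{j+1}$ if and only if $x'$ lifts modulo $\pi^j$. We may therefore assume $s<f$.

Let $0<s<f$, and suppose that $\tilde x$ is a lift modulo $\pi^2$. Since $[a](T)\equiv aT\pmod{T^Q}$, we get $\tilde x(\pi T)\equiv\tau(\pi)\tilde x(T)\pmod{\pi^2,T^Q}$. The coefficient of $T^{q^s}$ in $\tilde x$ is a unit, so $\pi^{q^s}\equiv\tau(\pi)\pmod{\pi^2}$. This is false, so the largest $j$ is $1$.

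Let $s=0$, so that $\tau$ is trivial on $\OO/\pi$. If $x'$ lifts modulo $\pi^j$, its linear term shows that $\tau(\pi)\equiv\pi\pmod{\pi^j}$. Conversely, this congruence implies that $\tau$ is trivial on $\OO/\pi^j$. Then $G$, with its action twisted by $\tau$, is a formal $\OO$-module over $\Ob'/\pi^j$. The isomorphism $x'$ lifts because deformations in height one are unique. So the largest $j$ is $\mu_0$.
\end{proof}

\subsection{Decomposition of the cycle}
Let $\Sigma_n$ be a set of representatives for
\[
\{g\in\Mat_h(\OO):\ord_K\det g=n\}/\Gamma_0 .
\]
Suppose that $r=v-fn\geq0$ and $g\in\Sigma_n$. Make $A_n/\pi$ into a $B$-algebra, using the transition map on the first factor and $b\mapsto\rho(b)^{q^r}$ on the second. Over this algebra, $\lambda(T)^{q^r}$ is a lift of $x$. So $A_n/\pi$ is a finite $B/I$-algebra. Let $C_g$ be its $(h-1)$-dimensional cycle on $\Spec B$, divided by $[A_n:A_0]$.

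\begin{thm}\label{ES}
We have an equality of cycles
\[
[B/I]=\sum_{0\leq n\leq v/f}\mu_{v-fn}\sum_{g\in\Sigma_n}C_g .
\]
\end{thm}

\begin{proof}
By Lemma~\ref{ci}, every component of either side lies over the prime $\pi A_0$. Choose $\Ob'$ as above, faithfully flat over the discrete valuation ring $(A_0)_{\pi A_0}$. It suffices to compare the zero-cycles obtained by base change to $\Ob'$.

We regard $X$ as a $p$-divisible group over $\Spec A_0$. Over $\Ob'$ it has a connected--\'etale sequence
\[
0\longrightarrow G\longrightarrow X\longrightarrow(K/\OO)^{h-1}\longrightarrow0 .
\]

\emph{Step 1: a moduli description.} Consider the following functor on $A_0/p^l$-algebras. It classifies $\OO$-stable finite flat subgroups $H\subset X$ of order $q^v$ such that each $a\in\OO$ acts on $\Lie(X/H)$ by $\tau(a)$. It is represented by a closed subscheme of a Grassmannian. This scheme has a single point over the closed point, with residue field $\FF$, so it is finite and local.

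On Artinian local rings with residue field $\FF$, taking kernels identifies the functor of $B/I$ with this one. So the scheme is $\Spec B/I$ for large $l$. The points of $B/I\otimes_{A_0}\Ob'$ are therefore subgroups $H\subset X_\Omega$ of this kind. Each is determined by $H(\Omega)$, since $G_\Omega$ has only one subgroup of each order.

\emph{Step 2: the left side.} Fix such an $H$, and let $n'$ be the length of the $\OO$-module $H(\Omega)$. The connected part $H^0$ has order $q^s$, where $s=v-fn'$. It is the kernel of a semilinear endomorphism $x'$ of $G_\Omega$.

Let $S$ be an Artinian local $\Ob'$-algebra with residue field $\Omega$. A lift of $H$ to $S$ consists of two pieces of data.

The first is an $\OO$-stable lift $H^0_S\subset G_S$ satisfying the condition on the Lie algebra. The quotient $G_S/H^0_S$, with its action twisted by $\tau^{-1}$, is then a formal $\OO$-module of height one, and so is isomorphic to $G_S$. Hence $H^0_S$ exists if and only if $x'$ lifts to $S$, and it is then unique. By Lemma~\ref{gross}, the condition is $\pi^{\ell(s)}S=0$.

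The second is an $\OO$-linear section of $X_S/H^0_S\to(K/\OO)^{h-1}$ over $H(\Omega)$. Since $G/H_S^0$ is divisible, these sections form a torsor under $\underline{\Hom}_\OO(H(\Omega),G/H_S^0)$. This is a connected finite flat group scheme of order $Q^{n'}$.

The local ring at $H$ thus has length
\begin{equation}\label{mult}
Q^{n'}\ell(s)=Q^{n'}\sum_{n'\leq n\leq v/f}\mu_{v-fn}.
\end{equation}

\emph{Step 3: the right side.} Fix $n$ and an $\Omega$-point of $A_n\otimes_{A_0}\Omega$. The Drinfeld basis gives a surjection
\[
(\OO/\pi^n)^h\longrightarrow X[\pi^n](\Omega),
\]
whose kernel $E_0$ is a free direct summand of rank one. As $g$ runs through $\Sigma_n$, the module $E$ of Proposition~\ref{rho}(4) runs through all submodules of length $n$. Composing $\lambda$ with Frobenius does not change the $\Omega$-points of its kernel. So $g$ sends our point to $H$ exactly when $E$ has image $H(\Omega)$.

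This requires $n'\leq n$. In that case $E\cap E_0$ is the unique submodule of $E_0$ of length $n-n'$. The possible $E$ then correspond to homomorphisms from $H(\Omega)$ to $E_0/(E\cap E_0)\cong\OO/\pi^{n'}$, and there are $Q^{n'}$ of these.

This count does not depend on the chosen point, and $A_n\otimes_{A_0}\Omega$ has length $[A_n:A_0]$. Hence the multiplicity of $H$ in $\sum_{g\in\Sigma_n}C_g$ is $Q^{n'}$ if $n\geq n'$, and zero otherwise. Summing over $n$ with the weights $\mu_{v-fn}$ gives \eqref{mult}.
\end{proof}

\begin{cor}\label{intformula}
If $x$ is regular, then $\Int(x)$ is finite and equals $\int\phi(g)\kappa_x(g)\,dg$, with $\phi$ as in Theorem~\ref{B}.
\end{cor}

\begin{proof}
The diagonal is defined by the $h-1$ elements $\Delta_i=u_i\otimes1-1\otimes u_i$. Let $g\in\Sigma_n$, and apply Lemma~\ref{eqs} with $t=(\pi,u_1,\dots,u_{h-1})$. It gives
\[
J_0=\bigl(\pi^{\mu_r},\ \rho(u_1)^{q^r}-u_1,\ \dots,\ \rho(u_{h-1})^{q^r}-u_{h-1}\bigr).
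\]
By \eqref{fixformula} and Lemma~\ref{res}, these $h$ elements form a system of parameters of the regular ring $A_n$. So $(\Delta_i)$ is a system of parameters on $A_n/\pi$, and its multiplicity on the cycle $\mu_rC_g$ is $i_0(x,g)$.

By Theorem~\ref{ES}, $(\Delta_i)$ is a system of parameters of $B/I$. As $B/I$ is Cohen--Macaulay, the colength $\Int(x)$ equals the multiplicity. Therefore
\[
\Int(x)=\sum_{0\leq n\leq v/f}\ \sum_{g\in\Sigma_n}i_0(x,g).
\]
Now apply \eqref{fixformula}.
\end{proof}

\section{Resultants and orbital integrals}\label{s5}

This section involves only the field $F$. We write $\ord=\ord_F$ and $\MM=\Mat_h(\OO_F)$. Let $w\in\GL_h(F)$ have irreducible characteristic polynomial $P_w\in\OO_F[T]$.

\begin{thm}\label{kernel}
Suppose that $\Phi\in C_c^\infty(\GL_h(F))$ vanishes on the conjugacy class of $w$. Then $\Orb(w,\HH\Phi)$ converges absolutely, and
\[
\int_{\GL_h(F)}\Phi(g)\,\frac{|\det g|^h}{|\Res(P_w,P_g)|}\,dg=\Orb(w,\HH\Phi).
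\]
\end{thm}

We will evaluate one oscillatory integral in two ways. The main point is that no mass escapes to the singular matrices when a cutoff is removed.

\subsection{Three estimates}
For a matrix $z$ with at least as many rows as columns, let $\|z\|$ be the largest absolute value of a maximal minor. This is the volume of the $\OO_F$-span of the rows. Write $(a;a')$ for the $2h\times h$ matrix with blocks $a$ and $a'$. For invertible $a$,
\begin{equation}\label{plucker}
\|(a;a')\|=|\det a|\cdot\|(1;a'a^{-1})\| .
\end{equation}
We use twice the fact that a lattice of rank $d$ has $O(q^{(d-1)i})$ sublattices of index $q^i$.

\begin{lem}\label{decay}
The function $\Phi^\natural$ of \eqref{cond} is locally constant, and $\Phi^\natural(g)=O(\|(1;g)\|^{-h})$.
\end{lem}

\begin{proof}
It is locally constant because $\widehat\Phi$ has compact support. We prove the bound for every Schwartz function on $\Mat_h(F)$. A fixed translation or scaling of $g$ changes $\|(1;g)\|$ by a bounded factor, so it is enough to treat $\one_\MM$. Put
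\[
I_g(s)=\int_\MM|\det\xi|^{-s}\psi(-\operatorname{tr}g\xi)\,d^+\xi .
\]
This is holomorphic near $s=0$, and $\one_\MM^\natural(g)=I'_g(0)/\log q$. The functional equation for the trivial representation \cite[Theorem 3.3]{GJ} gives
\[
I_g(s)=c(s)\int_{\MM-g}|\det y|^{s-h}\,d^+y
\]
in the sense of meromorphic continuation, with $c(s)$ independent of $g$.

By the Cartan decomposition and a translation by $\MM$, we may take $g=\operatorname{diag}(g_1,0)$. Here $g_1$ is diagonal of size $j$, with entries of absolute value greater than one. Then $\|(1;g)\|=|\det g_1|$. Taking a Schur complement turns the last integral into
\[
|\det g_1|^{s-h}\int_{\Mat_{h-j}(\OO_F)}|\det y|^{s-h}\,d^+y .
\]
So $I_g(s)=c_j(s)\|(1;g)\|^{s-h}$, where $c_j$ depends only on $j$ and is holomorphic at $0$. If $j>0$, then $I_g(0)=0$, so $c_j(0)=0$. If $j=0$, then $\|(1;g)\|=1$. In both cases $I_g'(0)=c_j'(0)\|(1;g)\|^{-h}$.
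\end{proof}

\begin{lem}\label{mean}
There is a constant $C$ such that, for every integral $2h\times h$ matrix $z$ of rank $h$ and every $t\geq1$,
\[
\avg_{e\in\varpi^t\Mat_{2h\times h}(\OO_F)}\|z+e\|^{-h}\leq C\|z\|^{-h}.
\]
\end{lem}

\begin{proof}
We may take $z$ diagonal with entries $\varpi^{d_i}$, where $d_i<t$ for $i\leq c$ and $d_i\geq t$ for $i>c$. Use the upper left $c\times c$ block of $z+e$ to clear the rest of the first $c$ rows and columns. These operations are integral. The remaining block is $\varpi^te'$, where $e'$ is uniformly distributed in $\Mat_{(2h-c)\times(h-c)}(\OO_F)$. So
\[
\|z+e\|=q^{-(d_1+\cdots+d_c)-t(h-c)}\|e'\|\geq\|z\|\,\|e'\| .
\]
If $c=h$ we are done. Otherwise, the rows of $e'$ lie in a given sublattice of index $q^i$ with probability $q^{-(2h-c)i}$. The average of $\|e'\|^{-h}$ is therefore at most a constant times
\[
\sum_{i\geq0}q^{(h-c-1)i}\,q^{-(2h-c)i}\,q^{hi}=\sum_{i\geq0}q^{-i}.\qedhere
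\]
\end{proof}

Let $L=F[w]$, with uniformizer $\varpi_L$ and residue degree $f_L=\ord\det\varpi_L$. After conjugating $w$, we may assume $\OO_L\subset\MM$. The compact open set $S=\MM\smallsetminus\MM\varpi_L$ is a fundamental domain for $\varpi_L^\ZZ$ acting on nonzero matrices from the right. Hence
\begin{equation}\label{orbS}
\Orb(w,\Psi)=\frac1{f_L}\int_{S\cap\GL_h(F)}\Psi(awa^{-1})\,da .
\end{equation}

\begin{lem}\label{conv}
We have $\int_S\|(a;aw)\|^{-h}\,d^+a<\infty$.
\end{lem}

\begin{proof}
For a lattice $\Lambda$ of row vectors, put $\Lambda^+=\Lambda+\Lambda w$, and let $d(\Lambda)$ be the length of $\Lambda^+/\Lambda$. Up to a constant, the integral is $\sum q^{-h\,d(\Lambda)}$, summed over lattices modulo $\varpi_L^\ZZ$.

Fix a lattice $\Lambda'$. Every $\Lambda$ with $\Lambda^+=\Lambda'$ lies in $\Lambda'\cap\Lambda'w^{-1}$, which has colength $d(\Lambda')$ in $\Lambda'$. Hence
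\[
\sum_{\Lambda^+=\Lambda'}q^{-h\,d(\Lambda)}\leq C\sum_{i\geq0}q^{(h-1)i}\,q^{-h(d(\Lambda')+i)}=C'q^{-h\,d(\Lambda')},
\]
with $C'$ independent of $\Lambda'$.

By the Cayley--Hamilton theorem, $h-1$ iterations of $\Lambda\mapsto\Lambda^+$ produce a $w$-stable lattice. Since $L$ is a field, there are only finitely many of these modulo $\varpi_L^\ZZ$. Applying the inequality $h-1$ times proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{kernel}}
On the class of $w$ we have $\HH\Phi=\Phi^\natural$. Absolute convergence follows from \eqref{plucker}, \eqref{orbS} and Lemmas~\ref{decay} and~\ref{conv}.

For $g$ in the support of $\Phi$, consider the linear map $B_g(a)=ga-aw$ on $\Mat_h(F)$. Its determinant is $\pm\Res(P_w,P_g)$, which is nonzero. It commutes with right multiplication by $L$. For $t\geq1$, define the absolutely convergent integral
\[
J_t=\int\Phi(g)\int_S\int_{\varpi^{-t}\MM}\ord(\det b)\,\psi\bigl(\operatorname{tr}(B_g(a)b)\bigr)\,d^+b\,d^+a\,d^+g .
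\]

\emph{First evaluation.} Let $\MM_g$ be the dual lattice of $B_g(\MM)$. It has volume $|\Res(P_w,P_g)|^{-1}$, and the dual of $B_g(\MM\varpi_L)$ is $\varpi_L^{-1}\MM_g$. For large $t$, both lattices lie in $\varpi^{-t}\MM$, uniformly in $g$. Integrating first over $a$, we see that the inner double integral is
\[
\int_{\MM_g}\ord(\det b)\,d^+b-|\det\varpi_L|^h\int_{\varpi_L^{-1}\MM_g}\ord(\det b)\,d^+b=f_L\vol(\MM_g).
\]
So, for large $t$,
\begin{equation}\label{first}
J_t=f_L\int\frac{\Phi(g)}{|\Res(P_w,P_g)|}\,d^+g .
\end{equation}

\emph{Second evaluation.} Write $J_t=\int_S\nu_t(a)\,d^+a$, where
\[
\nu_t(a)=\int_{\varpi^{-t}\MM}\ord(\det b)\,\widehat\Phi(ab)\,\psi(-\operatorname{tr}awb)\,d^+b .
\]
The characteristic function of $\varpi^{-t}\MM$ is the average of $\psi(-\operatorname{tr}eb)$ over $e\in\varpi^t\MM$. For invertible $a$, the substitution $\xi=ab$ gives
\[
\nu_t(a)=|\det a|^{-h}\avg_{e\in\varpi^t\MM}\bigl(\Phi^\natural-\ord(\det a)\,\Phi\bigr)\bigl((aw+e)a^{-1}\bigr).
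\]
If $g=(aw+e)a^{-1}$, then $B_g(a)=e$. But $B_g(a)$ is bounded away from zero for $a\in S$ and $g$ in the support of $\Phi$. So the term involving $\Phi$ vanishes for large $t$.

Let $S_j$ be the set of $a\in S$ with $|\det a|\leq q^{-j}$. The complement $S\smallsetminus S_j$ is a compact subset of $\GL_h(F)$. On it, $\nu_t(a)=|\det a|^{-h}\Phi^\natural(awa^{-1})$ once $t$ is large.

For $t\geq j$, the set $S_j$ is stable under translation by $\varpi^t\MM$. We may therefore average over such translations of $a$ as well. Since $w\in\MM$, Lemmas~\ref{decay} and~\ref{mean} give, for large $t$,
\begin{align*}
\int_{S_j}|\nu_t(a)|\,d^+a
&\leq C\int_{S_j}\ \avg_{e,e'\in\varpi^t\MM}\|(a+e';aw+e)\|^{-h}\,d^+a\\
&\leq C'\int_{S_j}\|(a;aw)\|^{-h}\,d^+a ,
\end{align*}
with constants independent of $j$ and $t$. By Lemma~\ref{conv}, the last integral tends to zero as $j\to\infty$. Therefore
\[
\lim_{t\to\infty}J_t=\int_S|\det a|^{-h}\Phi^\natural(awa^{-1})\,d^+a .
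\]
Haar measure on $\GL_h(F)$ is a constant multiple of $|\det a|^{-h}d^+a$. Comparing with \eqref{first} and \eqref{orbS} proves the theorem. \qed

\section{Proof of main theorems}\label{s6}

\subsection{Base change}\label{bc}
The element $\Nm g$ is conjugate to the norm of \cite{AC} for the generator $\tau^{-1}$. We use two results from \cite[Chapter 1]{AC}.
\begin{itemize}
\item For every $\phi\in C_c^\infty(\GL_h(K))$ there is $\Phi\in C_c^\infty(\GL_h(F))$ whose regular orbital integrals match the twisted orbital integrals of $\phi$, and vanish at elements that are not norms (Proposition 3.1).
\item If $K/F$ is unramified and $\phi$ is spherical, one may take for $\Phi$ the spherical function whose Satake transform is obtained from that of $\phi$ by $\alpha_i\mapsto\alpha_i^k$ (Theorem 4.5).
\end{itemize}
Matching functions satisfy \eqref{transfer}, by the ordinary and twisted Weyl integration formulas.

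\begin{proof}[Proof of Theorems~\ref{B} and~\ref{C}]
The first formulas in the two theorems are Corollary~\ref{intformula} and \eqref{fixformula}. Let $x$ be regular, and let $\phi$ be the test function on $\GL_h(K)$ in either theorem.

As $g$ runs over the support of $\phi$, the polynomials $P_{\Nm g}$ form a compact set that does not contain $P_x$. So a transfer vanishing on the class of $w$ exists: multiply any transfer by a suitable locally constant function of $P_g$. Let $\Phi$ be any transfer with this property.

The function $u(P)=|P(0)|^h/|\Res(P_x,P)|$ is continuous away from $P_x$. We may change it near $P_x$ without affecting either side of \eqref{transfer}. Hence \eqref{transfer} and Theorem~\ref{kernel} give $\int\phi(g)\kappa_x(g)\,dg=\Orb(w,\HH\Phi)$.
\end{proof}

\subsection{The unramified case}
For a spherical function $\Phi$ on $\GL_h(F)$, let $\Sat\Phi(\alpha)$ be the Satake transform of $\Phi\,|\det|^{(h-1)/2}$, where $\alpha=(\alpha_1,\dots,\alpha_h)$. Restricting $\Phi$ to $\ord_F\det=d$ corresponds to taking the homogeneous part of degree $d$. Put
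\[
\mathcal L(\alpha)=\prod_i(1-\alpha_i)^{-1},\qquad p_r(\alpha)=\sum_i\alpha_i^r,\qquad\alpha_i^*=(q\alpha_i)^{-1}.
\]
The unramified computation and the functional equation of \cite{GJ} read
\begin{equation}\label{gj}
\Sat\one=\mathcal L,\qquad
\frac{\Sat\widehat\Phi(\alpha^*)}{\mathcal L(\alpha^*)}=\frac{\Sat\Phi(\alpha)}{\mathcal L(\alpha)} .
\end{equation}
By the spherical Plancherel formula \cite{Ma}, $\Sat$ extends to an isometry from the spherical functions in $L^2(\Mat_h(F))$ to an $L^2$-space on the torus $|\alpha_i|=q^{-1/2}$. On this torus $|\mathcal L(\alpha)|=|\mathcal L(\alpha^*)|$. So the functional equation extends to all these functions by continuity.

\begin{lem}\label{satake}
For spherical $\Phi\in C_c^\infty(\GL_h(F))$, we have on this torus
\[
\Sat(\HH\Phi)=\Sat\Phi\cdot\sum_{r\geq1}\bigl(p_r(\alpha)+p_r(\alpha^*)\bigr).
\]
\end{lem}

\begin{proof}
Multiplication by $\ord_F\det$ corresponds to the operator $\mathcal E=\sum_i\alpha_i\,\partial/\partial\alpha_i$. It may be applied termwise to $\Sat\widehat\Phi$, which is $\mathcal L$ times a Laurent polynomial. The substitution $\alpha\mapsto\alpha^*$ changes the sign of $\mathcal E$. Applying \eqref{gj} to $\Phi^\natural$ and to $\Phi$, we get
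\[
\Sat\Phi^\natural=-\frac{\mathcal L(\alpha)}{\mathcal L(\alpha^*)}\,\mathcal E\Bigl(\frac{\mathcal L(\alpha^*)}{\mathcal L(\alpha)}\,\Sat\Phi\Bigr)
=-\mathcal E\Sat\Phi+\Sat\Phi\cdot\mathcal E\log\frac{\mathcal L(\alpha)}{\mathcal L(\alpha^*)} .
\]
Adding $\mathcal E\Sat\Phi$ gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Here $f=k$. The automorphism $\tau$ acts on $\OO/\pi$ by the $q^v$-power map, so $k\nmid v$. We have
\[
\Sat\Psi_s=\mathcal L(q^{-s}\alpha)\prod_{j=1}^{k-1}\mathcal L(\zeta^j\alpha).
\]
In particular $\Sat\Psi_0=\mathcal L(\alpha^k)$, which has no term of degree $v$. So $\Orb(w,\Psi_0)=0$. Moreover,
\begin{equation}\label{deriv}
-\frac1{\log q}\,\frac d{ds}\Big|_{s=0}\Sat\Psi_s=\mathcal L(\alpha^k)\sum_{r\geq1}p_r(\alpha).
\end{equation}

Let $\phi$ be as in Theorem~\ref{B}, and let $\Phi$ be its spherical transfer. Then $\Sat\Phi$ is the part of $\mathcal L(\alpha^k)$ of degree less than $v$. So $\Phi$ vanishes on the class of $w$.

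In Lemma~\ref{satake}, the terms $p_r(\alpha^*)$ have negative degree, so they do not contribute in degree $v$. Hence $\Sat(\HH\Phi)$ and \eqref{deriv} have the same part of degree $v$. The corresponding functions therefore agree where $\ord_F\det=v$, and in particular on the class of $w$. Theorem~\ref{B} completes the proof.
\end{proof}

\section{Two special cases}\label{s7}

In this section $K/F$ is unramified.

\subsection{The linear AFL}\label{quad}
Let $\mathcal M_0$ be the deformation space of $\GG$ as a formal $\OO_F$-module. Then $\NN_0\subset\mathcal M_0$ is the locus where $\OO$ lifts. For $\gamma\in\OO_D^\times$, the translate $\gamma\NN_0$ is the locus where $\gamma\OO\gamma^{-1}$ lifts. A semilinear $x$ has $v>0$, so $1+x$ is a unit.

\begin{lem}\label{twocycles}
For every $k\geq2$, we have $\NN_0\cap(1+x)\NN_0=Z(x)$ as formal schemes.
\end{lem}

\begin{proof}
Write $\OO=\OO_F[a]$. Then $\tau a-a$ is a unit, and
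\[
(1+x)a(1+x)^{-1}=a+(\tau a-a)\bigl(1-(1+x)^{-1}\bigr).
\]
On $\NN_0$, the left side therefore lifts exactly where the automorphism $1+x$ lifts.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
Let $k=2$. Let $\gamma\in\OO_D^\times$ have irreducible invariant polynomial $P_\gamma$ in the sense of \cite{L1}, with $P_\gamma(0)P_\gamma(1)\neq0$. Write $\gamma=\gamma_++\gamma_-$, with $\gamma_+$ linear and $\gamma_-$ semilinear. Their valuations have different parity, so $\gamma_+$ is a unit.

Put $x=\gamma_-\gamma_+^{-1}$. Then $P_\gamma$ is the characteristic polynomial of $(1-x^2)^{-1}$, so $x$ is regular. Also $\gamma\NN_0=(1+x)\NN_0$. The two cycles are regular and of complementary dimension. By Lemma~\ref{twocycles}, their intersection number is $\Int(x)$.

A matching element of $\GL_{2h}(F)$ is $g=1+\theta$, where $\theta=\left(\begin{smallmatrix}0&w\\1&0\end{smallmatrix}\right)$. Let $H'=\GL_h(F)\times\GL_h(F)$. The orbital integral in \cite{L1} is
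\[
O(s)=\int_{(H'\times H')/L^\times}\one_{\GL_{2h}(\OO_F)}(h_1^{-1}gh_2)\,\eta(h_2)\,|h_1h_2|^s\,dh_1\,dh_2 ,
\]
where characters are evaluated on $(a,b)\in H'$ through $\det(a^{-1}b)$. The stabilizer is $L^\times=F[w]^\times$, and we normalize its measure by $\vol(L^\times/\varpi^\ZZ)=h$. This choice reflects the use of a single connected component on the geometric side; compare \cite[\S1.4]{HL}.

Put $\Lambda^{(i)}=h_i\OO_F^{2h}$. The integrand is nonzero exactly when $g\Lambda^{(2)}=\Lambda^{(1)}$. Both lattices split along $F^h\oplus F^h$, so this forces $\Lambda^{(2)}\subset\Lambda^{(1)}$ and $\theta\Lambda^{(2)}\subset\Lambda^{(1)}$. Since $|\det g|=1$, the condition is equivalent to
\[
\Lambda^{(1)}=\Lambda^{(2)}=\Lambda_1\oplus\Lambda_0\qquad\text{with}\qquad\Lambda_0\supset\Lambda_1\supset w\Lambda_0 .
\]
Such a chain has weight $(-1)^{d_0}q^{2sd_0}$. As $d_0+d_1=v$ is odd, \eqref{chains} gives $O(s)=-\Orb(w,\Psi_{-2s})$. By Theorem~\ref{A},
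\[
-(2\log q)^{-1}O'(0)=\Int(x).\qedhere
\]
\end{proof}

\subsection{A closed formula in height two}

\begin{prop}
Let $h=2$, let $k\geq2$ be arbitrary, and suppose that $v$ is odd. Then
\[
\Int(x)=\sum_{\substack{i,j\geq0\\k(i+j)<v}}q^{\min(kj,\,v-kj)} .
\]
\end{prop}

\begin{proof}
The constant term of $P_x$ has odd valuation, so $P_x$ is not a square and $x$ is regular. We identify spherical functions with their transforms under $\Sat$.

Let $w'$ be elliptic with $\ord_F\det w'=d>0$. Apply Theorem~\ref{kernel} and Lemma~\ref{satake} to the characteristic function of $\GL_2(\OO_F)$. The resultant is a unit on its support, so $\Orb(w',p_d)=1$.

The characteristic function of $\varpi\GL_2(\OO_F)$ has transform $q^{-1}\alpha_1\alpha_2$. For $a,b\geq0$ with $a+b=v$, it follows that
\[
\Orb(w,\alpha_1^a\alpha_2^b+\alpha_1^b\alpha_2^a)=q^{\min(a,b)} .
\]
The part of \eqref{deriv} of degree $v$ is the sum of $\alpha_1^{v-kj}\alpha_2^{kj}+\alpha_1^{kj}\alpha_2^{v-kj}$ over the pairs $(i,j)$ in the statement. Now apply Theorem~\ref{A}.
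\end{proof}

\end{document}
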